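\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amscd}

\newcommand{\fa}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\DD}{{\bf D}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lo}{\otimes^{\bf L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Cone}{Cone}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
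\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{On the global and relative forms of Swan's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every regular algebra over a quasi-excellent ring is a filtered inductive limit of regular algebras of finite type, and that this property characterizes quasi-excellence. The approximation also holds for separated regular Noetherian schemes.
\end{abstract}

\maketitle

\section*{Introduction}

Many problems on regular rings, the Bass--Quillen Conjecture among them, pass to filtered inductive limits. This leads to the following question.

\begin{Question}\label{q}
Let $A$ be a Noetherian ring and $R$ an $A$-algebra which is a regular ring. Is $R$ a filtered inductive limit of regular rings of finite type over $A$?
\end{Question}

Swan asked this for $A=\ZZ$ and $R$ local, allowing localizations of algebras of finite type. The answer has long been known to be positive

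i) when $A$ and the morphism $A\to R$ are regular, by General N\'eron Desingularization (see \cite{P1}, \cite{Sw}),

ii) in Swan's setting, when $R$ contains a field, is unramified, or is excellent Henselian (see \cite[Theorem 3.1]{P2}).

\noindent Popescu later settled Swan's case completely.

\begin{Theorem}[{Popescu \cite[Theorems 1.3, 3.8]{P3}}]\label{pop}
Every regular local ring can be written as a filtered inductive limit of regular local rings which are essentially of finite type over $\ZZ$.
\end{Theorem}

For ramified rings which are not local, the closest result known to us is \cite[Lemma 5.3]{Tu}. It gives a factorization of $E\to R$ through a regular ring essentially of finite type when $R$ is a regular semilocal domain of characteristic zero containing $1/2$, and $E$ is smooth away from an element lying in just one maximal ideal of $R$.

Here we determine the base rings over which Question \ref{q} always has a positive answer: \emph{they are exactly the quasi-excellent rings} (Theorems \ref{main} and \ref{conv}). No condition is imposed on $A\to R$, and $R$ need not be local, excellent or of finite dimension. In particular, every regular ring is a filtered inductive limit of regular rings of finite type over $\ZZ$. Theorem \ref{main} is in fact about schemes: \emph{a separated regular Noetherian scheme over a quasi-excellent Noetherian base is a limit of regular schemes of finite type, with affine transition maps}. It yields a non-affine form of i) for quasi-excellent $A$ (Corollary \ref{sm}).

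We use neither Theorem \ref{pop} nor General N\'eron Desingularization. Singularities are removed by adjoining generic solutions of linear systems, as in Hochster's forcing algebras \cite{Ho}. Section 1 is a higher dimensional analogue of N\'eron's smoothening \cite{N}, where the blowing up is replaced by an explicit chart of a derived Weil restriction (see \cite{HKR} for this point of view on blowing up). Section 2 adapts the Cohen factorizations of \cite{AFH}. The relaxed equations in Lemma \ref{res} and the Noetherian induction in Proposition \ref{fact} are ideas from the proof of General N\'eron Desingularization.

Regular rings are Noetherian, and the factorizations of local morphisms below are by local morphisms. Given $B\to R$ and $\rr\in\Spec R$, we say that $B$ is \emph{regular at} $\rr$ if its localization at the contraction of $\rr$ is regular. A \emph{G-ring} is a Noetherian ring whose local rings have geometrically regular formal fibers. It is \emph{quasi-excellent} if moreover its algebras of finite type have open regular loci. Complexes are indexed homologically, $V[1]_i=V_{i-1}$, and $Z_i(V)$ is the module of $i$-cycles.

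We use the Jacobi--Zariski sequence of Andr\'e--Quillen homology, its compatibility with localization, filtered limits and Tor-independent base change, and the following two facts (see \cite{An}). If $J$ is generated by a regular sequence, then $H^i(C,C/J,-)=0$ for $i\geq 2$. If $B$ is Noetherian local and $k$ is an extension of its residue field, then $H_2(B,k,k)$ has finite dimension over $k$, and it vanishes if and only if $B$ is regular.

\section{Regular quotients of local rings}

Let $D$ be a local ring, not necessarily Noetherian, and $\fa$ a finitely generated proper ideal. An \emph{$\fa$-complex} is a bounded complex $W$ of finite free $D$-modules which is exact outside $V(\fa)$. For $b\in Z_0(W)$ set
$$D(W,b)=D[Z]/(\partial Z-b),$$
where $Z$ is the generic element of $W_1$. Outside $V(\fa)$ the complex $W$ is locally split exact, so there $D(W,b)$ is locally a polynomial algebra. An \emph{$\fa$-step} is a local morphism from $D$ to the localization of some $D(W,b)$ at a prime. An \emph{$\fa$-tower} is a finite composite of steps, taken with respect to the extensions of $\fa$. It is essentially smooth outside $V(\fa)$, and it is also a tower for any smaller finitely generated ideal.

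We can adjoin a free variable by a step, using $D\xrightarrow{1}D$ in degrees $2,1$. Using a Koszul complex, we can adjoin a solution of $g=\sum g_iZ_i$ whenever $V(g_1,\ldots,g_s)\subset V(\fa)$.

\begin{Example}
Let $S$ be regular local of dimension two with maximal ideal $\fa=(a_1,a_2)$, and let $D$ be the singular local ring of $S[x,y]/(a_1x+a_2y)$ at $(\fa,x,y)$. The pair $(x,y)$ is a Koszul $1$-cycle. The step which makes it a boundary imposes $x=-a_2Z$, $y=a_1Z$, and gives a localization of the regular ring $S[Z]$.
\end{Example}

For the next three lemmas we fix the following situation.

\smallskip
$(*)$ \emph{$C$ is a Noetherian local ring, $(S,\nn)=C/J$ is regular of dimension $d\geq1$, and $C$ is regular at all nonmaximal primes of $S$. The elements $a_1,\ldots,a_d\in C$ lift a regular system of parameters of $S$, and $\fa=(a_1,\ldots,a_d)$.}
\smallskip

We look for an $\fa$-tower after which the conormal module of $S$ is free.

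Let $\mathcal P\to S$ be a simplicial resolution over $C$, built step by step as in \cite[Chapter IX]{An}. Thus $\mathcal P$ is obtained from $C$ by adjoining finite sets $X_i$ of variables of degree $i\geq 1$, together with their degeneracies. For $x\in X_i$, the face $d_0x=w_x$ is a normalized cycle involving only the $X_j$ with $j<i$, and the other faces are zero. An extension over $x$ of a morphism $\theta$ of simplicial algebras is the same as a normalized $i$-chain of the target with boundary $\theta(w_x)$.

Set $\mathcal I=\Ker(\mathcal P\to S)$ and let $\Gamma$ be the normalized complex of $\mathcal I/\mathcal I^2$. Then $\Gamma_0=J/J^2$, the $S$-module $\Gamma_i$ is free on $X_i$ for $i\geq 1$, and $\Gamma/\Gamma_0$ is the cotangent complex of $S$ over $C$. Since $\mathcal I$ is acyclic, $\pi_0(\mathcal I^2)=0$, and so
\begin{equation}\label{ex}
\Gamma_2\to\Gamma_1\to\Gamma_0\to0
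\end{equation}
is exact. Put $e=2d+3$, $L=(\Gamma_e\to\cdots\to\Gamma_1)$ and $L^\vee=\Hom_S(L,S)$. The complex $L^\vee$ lies in degrees $-1,\ldots,-e$.

\begin{Lemma}\label{sub}
There is a subcomplex $L'\subset L^\vee$, with homology only in degrees $-1$ and $-e$, such that the terms of $Q=L^\vee/L'$ have finite length.
\end{Lemma}

\begin{proof}
At each nonmaximal prime of $S$ the ideal $J$ is generated by a regular sequence. Hence $H_{-i}(L^\vee)=H^i(C,S,S)$ has finite length for $1<i<e$. Take $L'_{-1}=L^\vee_{-1}$. Suppose that $1<i<e$ and that $L'_{-i+1}$, of finite colength, has been chosen. Then $Z_{-i}(L^\vee)/\partial L'_{-i+1}$ has finite length. By Artin--Rees, $\nn^rL^\vee_{-i}\cap Z_{-i}(L^\vee)\subset\partial L'_{-i+1}$ for some $r$. The choice $L'_{-i}=\partial L'_{-i+1}+\nn^rL^\vee_{-i}$ makes $L'$ exact in degree $-i$. Finally take $L'_{-e}=L^\vee_{-e}$.
\end{proof}

Fix $n>d$ with $\nn^{n-d}Q=0$. Let $\Lambda=\ZZ[t_1,\ldots,t_d]$ act on $C$ by $t_i\mapsto a_i$, and set $\ft=(t_1,\ldots,t_d)$, $\Lambda_j=\Lambda/\ft^j$, $S_n=S/\nn^n$. As $a_1,\ldots,a_d$ is a regular sequence on $S$, we have $(\ft^i/\ft^j)\Lo_\Lambda S=\nn^i/\nn^j$ for $0\leq i\leq j$.

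We need a finite model for $-\Lo_\Lambda C$. The \emph{nerve} of a ring surjection $E\to E/I$ is the simplicial $E$-algebra whose $i$-th term is the $(i+1)$-fold fiber product of $E$ over $E/I$. Its normalized complex is $I\to E$. Let $\mathcal K$ be the termwise tensor product over $\ZZ$ of the nerves of $\ZZ[u_i]\to\ZZ[u_i]/(u_i)$, $1\leq i\leq d$. For a $\Lambda$-module $V$ which is finite free over $\ZZ$, set
$$V^\natural=(V\otimes_\ZZ C)\otimes_{\ZZ[u]}\mathcal K,\qquad u_i\mapsto t_i\otimes1-1\otimes a_i .$$
For simplicial $V$ take the diagonal. This functor is exact and respects algebras, modules over them and derivations. The terms of $V^\natural$ are finite free over $C$. For constant $V$, the normalized complex of $V^\natural$ vanishes in degrees $>d$. By Eilenberg--Zilber it is homotopy equivalent to the Koszul complex of $u$ on $V\otimes_\ZZ C$, so it represents $V\Lo_\Lambda C$.

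Let $\mathcal V$ be the nerve of $\Lambda_{2n}\to\Lambda_n$ and $K$ the normalized complex of $\mathcal V^\natural$. It lies in degrees $0,\ldots,d+1$ and represents $\Lambda_n\Lo_\Lambda C$, so it is an $\fa$-complex. The submodule $C\cdot1$ is a direct summand of $K_0=\Lambda_{2n}\otimes_\ZZ C$. Hence
$$G=(K/C\cdot 1)\otimes_CS$$
is a bounded complex of finite free $S$-modules, and $G\cong\nn^n[1]$ in the derived category $\DD(S)$.

\begin{Lemma}\label{dil}
There are an $\fa$-tower $C\to C_1$, a $C$-morphism $C_1\to S$ with kernel $J_1$, and a morphism of simplicial $C$-algebras $\theta:\mathcal P\to\mathcal V^\natural\otimes_CC_1$ with the following properties, where $M_1=J_1/J_1^2$.
\begin{enumerate}
\item Modulo $J_1$, $\theta$ is the composite $\mathcal P\to S\to\mathcal V^\natural\otimes_CS$.
\item $\theta$ induces a chain map $v:L\to G\otimes_SM_1$, and for every $S$-module $N$ the rule $\lambda\mapsto(1\otimes\lambda)v$ is an isomorphism
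$$\Hom_S(M_1,N)\cong Z_0(L^\vee\otimes_SG\otimes_SN).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
We treat the variables of $\mathcal P$ one at a time, by increasing degree. Let $x\in X_i$, and suppose that $\theta$ is defined on the previous variables, over a tower $D$, and satisfies (1). Then $\theta(w_x)$ is an $(i-1)$-cycle of $K\otimes_CD$. It vanishes over $S$ because $w_x\in\mathcal I$. Adjoin a generic element $Z_x$ of $K_i$ subject to $\partial Z_x=\theta(w_x)$, send $Z_x$ to $0$ in $S$, localize, and put $\theta(x)=Z_x$. This is an $\fa$-step. For $i>d+2$ there are no unknowns and no equations, so we obtain a finite tower satisfying (1).

By (1), $\theta$ induces an $S$-linear simplicial map $\mathcal I/\mathcal I^2\to\mathcal V^\natural\otimes_CM_1$, and likewise at each intermediate stage. In the step above, a map from the new conormal module to $N$ consists of a map $\lambda$ from the old one together with an element of $K_i\otimes_CN$ whose boundary is $\lambda\theta(w_x)$. The class of $w_x$ in $\Gamma$ is $\partial x$. By induction, $\Hom_S(M_1,N)$ is therefore the module of chain maps $\Gamma\to K\otimes_CN$ which send $\Gamma_0$ into $1\otimes N$. By \eqref{ex} these correspond bijectively to chain maps $\Gamma/\Gamma_0\to G\otimes_SN$. As $e\geq d+2$, we may replace $\Gamma/\Gamma_0$ by $L$.
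\end{proof}

The next lemma is the main point. It lifts a suitable image of the cycle $v$ from $J_1/J_1^2$ to $J_1$.

\begin{Lemma}\label{lin}
There are an $\fa$-complex $W$ over $C_1$, a chain map $\psi:L^\vee\otimes_SG\to W\otimes_{C_1}S$ and a cycle $b\in J_1W_0$ such that
\begin{enumerate}
\item $\Cone(\psi)[-1]\cong L'\Lo_S\nn^n[1]$ in $\DD(S)$,
\item the image of $b$ in $W_0\otimes_{C_1}M_1$ is $(\psi\otimes1)(v)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Lifting complexes.} Set $\mathcal B=\Lambda_n^\natural$ and $\mathcal T=\mathcal B\otimes_C\mathcal P$. Composing $\theta$ with $\mathcal V^\natural\to\mathcal B$ and extending $\mathcal B$-linearly, we get a morphism of simplicial rings $\sigma:\mathcal T\to\mathcal B\otimes_CC_1$. The natural maps $\mathcal T\to\mathcal B\otimes_CS\to S_n$ are weak equivalences. So they identify the derived categories of modules, compatibly with derived tensor products (see \cite[II.6]{Q}). Extension of scalars along $\sigma$, followed by restriction to $C_1$, is thus an exact functor
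$$\Theta:\DD(S_n)\simeq\DD(\mathcal T)\to\DD(C_1).$$
By Lemma \ref{dil}(1), $\sigma$ reduces modulo $J_1$ to the natural map $\mathcal T\to\mathcal B\otimes_CS$. Hence there is an isomorphism in $\DD(S)$, natural in $U\in\DD(S_n)$,
\begin{equation}\label{red}
\Theta(U)\Lo_{C_1}S\cong U .
\end{equation}
Let $V$ be a simplicial $\Lambda_n$-module with terms finite free over $\ZZ$. The object $V\Lo_\Lambda S$ corresponds to the $\mathcal T$-module $V^\natural\otimes_C\mathcal P=V^\natural\Lo_{\mathcal B}\mathcal T$. Since $\sigma$ is $\mathcal B$-linear, its extension along $\sigma$ is
\begin{equation}\label{nat}
\Theta(V\Lo_\Lambda S)\cong V^\natural\otimes_CC_1 .
\end{equation}
For $V=\Lambda_1$ this says that $\Theta(S/\nn)$ is the Koszul complex of $a_1,\ldots,a_d$ over $C_1$. By d\'evissage, $\Theta(U)$ is represented by an $\fa$-complex whenever the total homology of $U$ has finite length.

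\emph{Lifting a cycle.} Since $\ft^n/\ft^{2n}$ has square zero, $\mathcal H=\mathcal V/\Lambda_{2n}$ is a simplicial $\Lambda_n$-module and the projection $\delta:\mathcal V\to\mathcal H$ is a $\Lambda$-derivation. Explicitly, $\delta(f_0,\ldots,f_i)=(f_j-f_0)_{j\geq 1}$. We have $\mathcal H^\natural\otimes_CS\cong(\nn^n/\nn^{2n})[1]$ in $\DD(S)$, and the map from $G$ to this object induced by $\delta$ is the projection $\nn^n[1]\to(\nn^n/\nn^{2n})[1]$.

Let $\mathcal E\subset\Omega_{\mathcal P/C}\otimes_{\mathcal P}\mathcal T$ be the simplicial submodule generated by the $dx$ with $x\in X_1\cup\cdots\cup X_e$. It is built from finitely many free cells, so it is dualizable, and it corresponds to $L\otimes_SS_n$. Put $U=L^\vee\otimes_S(\nn^n/\nn^{2n})[1]$. Dualizability and \eqref{nat} give, naturally in the $C_1$-module $N$,
\begin{equation}\label{hom}
\Theta(U)\Lo_{C_1}N\cong\RHom_{\mathcal T}(\mathcal E,\mathcal H^\natural\otimes_CN),
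\end{equation}
where $\mathcal T$ acts on $\mathcal H^\natural\otimes_CN$ through $\sigma$. If $N$ is an $S$-module, then $\mathcal P$ acts through $S$, the right side is $\RHom_S(L,\mathcal H^\natural\otimes_CN)=U\Lo_SN$, and \eqref{hom} is the isomorphism given by \eqref{red}.

The composite $\delta\theta:\mathcal P\to\mathcal H^\natural\otimes_CC_1$ is a $C$-derivation. By Lemma \ref{dil}(1) it takes values in $\mathcal H^\natural\otimes_CJ_1$. It gives a $\mathcal T$-linear map $\mathcal E\to\mathcal H^\natural\otimes_CJ_1$, hence by \eqref{hom} a class
$$\xi\in H_0(\Theta(U)\Lo_{C_1}J_1).$$
Modulo $J_1^2$ this map sends $dx$ to $\delta(v(x))$. So the image of $\xi$ in $H_0(U\Lo_SM_1)$ is the class of $\delta v$.

\emph{Passing to $Q$.} The Eagon--Northcott resolution $F^\Lambda$ of $\ft^n$ has $F^\Lambda_i$ graded free on generators of degree $n+i$, for $0\leq i<d$. Dividing by the part of degree $\geq2n$ gives a resolution of $\ft^n/\ft^{2n}$ with terms $F^\Lambda_i\otimes_\Lambda\Lambda_{n-i}$. All these modules are Tor-independent of $S$. Thus $F=F^\Lambda\otimes_\Lambda S$ is a free resolution of $\nn^n$, and its quotient $\bar F$, with $\bar F_i=F_i/\nn^{n-i}F_i$, is a resolution of $\nn^n/\nn^{2n}$ by $S_n$-modules. By the choice of $n$ we have $Q\otimes_S\bar F=Q\otimes_SF$. We obtain a morphism in $\DD(S_n)$
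$$\rho:U\cong L^\vee\otimes_S\bar F[1]\to Q\otimes_SF[1].$$
In $\DD(S)$, its composite with $1\otimes\delta:L^\vee\otimes_SG\to U$ is the natural map $L^\vee\otimes_SF[1]\to Q\otimes_SF[1]$, whose kernel is $L'\otimes_SF[1]$.

Let $W$ be an $\fa$-complex representing $\Theta(Q\otimes_SF[1])$. By \eqref{red}, $W\otimes_{C_1}S\cong Q\otimes_SF[1]$ in $\DD(S)$. Let $\psi$ be a chain map representing $\rho(1\otimes\delta)$. Then (1) holds. Let $b\in J_1W_0$ be a cycle representing the image of $\xi$ under $\Theta(\rho)$. By the naturality of \eqref{red}, the image of $b$ in $W\otimes M_1$ is homologous to $(\psi\otimes1)(v)$. Since $W_1\otimes J_1\to W_1\otimes M_1$ is onto, we get (2) after changing $b$ by a boundary.
\end{proof}

\begin{Theorem}\label{surj}
Let $(C,\mm)$ be a Noetherian local ring and $S$ a regular local quotient of $C$. Suppose that $C$ is regular at all nonmaximal primes of $S$. Then $C\to S$ factors through an $\mm$-tower $C\to C'$ with $C'$ regular.
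\end{Theorem}

\begin{proof}
Let $d=\dim S$, let $a_1,\ldots,a_d$ lift a regular system of parameters of $S$, and set $\fa=(a_1,\ldots,a_d)$. Let $g_1,\ldots,g_s$ generate $\fa+\mm^2$. For each $g$ in a finite generating set of $\mm$, the equation $g=\sum g_iZ_i$ is solvable in $S$. Adjoining generic solutions and localizing, we factor $C\to S$ through an $\mm$-tower $C\to C_0$. By Nakayama's lemma $\mm C_0=\fa C_0$. If $d=0$, then $C_0=C_0/\mm C_0$ is a localization of a polynomial ring over a field, and we are done. If $d>0$, then $C_0\to S$ satisfies $(*)$. So we may assume $(*)$, and it suffices to find a regular $\fa$-tower.

Take $C_1,W,\psi,b$ as in Lemmas \ref{dil} and \ref{lin}. Map $C_1(W,b)$ to $S$ by $Z\mapsto0$, and let $C'$ be the corresponding localization. Set $J'=\Ker(C'\to S)$ and $M'=J'/J'^2$. A map from $M'$ to an $S$-module $N$ is a pair consisting of $\lambda:M_1\to N$ and $z\in W_1\otimes N$ with $\partial z=(1\otimes\lambda)(b)$. Let $\Psi=\Cone(\psi)[-1]$, a bounded complex of finite free $S$-modules. The two lemmas give, naturally in $N$,
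$$\Hom_S(M',N)\cong Z_0(\Psi\otimes_SN),\qquad \Psi\otimes_SN\cong L'\Lo_S\nn^n\Lo_SN[1].$$
Now $L'$ has homology only in degrees $-1$ and $-e$, and $S$ has global dimension $d$. So the homology of $\Psi\otimes_SN$ lies in degrees $\geq0$ and in degrees $\leq-e+2d+1=-2$. Thus $H_{-1}(\Psi\otimes_SN)=0$ for all $N$.

Let $N\to N''$ be a surjection with kernel $N'$. The obstruction to lifting a $0$-cycle from $\Psi\otimes N''$ to $\Psi\otimes N$ lies in $H_{-1}(\Psi\otimes N')=0$. Therefore $\Hom_S(M',-)$ is exact and $M'$ is free, say of rank $r$. Hence the maximal ideal of $C'$ has $r+d$ generators. On the other hand $\fa\not\subset J'$, so $C'_{J'}$ is essentially smooth over $C_J$. It is therefore regular, of dimension $r$. It follows that $\dim C'\geq r+d$, and $C'$ is regular.
\end{proof}

\section{Regular local rings over G-rings}

We next remove the surjectivity hypothesis from Theorem \ref{surj}. Formal fibers enter only in the following lemma.

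\begin{Lemma}\label{coh}
Let $B\to S$ be a local morphism from a local G-ring to a complete Noetherian local ring. There is a factorization $B\to C\to S$ through a complete Noetherian local ring such that
\begin{enumerate}
\item $B\to C$ is flat with regular closed fiber, and $C\to S$ is surjective,
\item $C$ is regular at every prime of $S$ at which $B$ is regular.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $B\to\hat B$ is regular, we may assume $B$ complete. Let $\kappa$ be its residue field. Write $B$ and $S$ as quotients of $A=V[[x_1,\ldots,x_s]]$ and $A'=V'[[x']]$, where $V,V'$ are coefficient fields if $\kappa$ has characteristic $0$, and Cohen rings if it has characteristic $p>0$. By formal smoothness, $A\to S$ lifts to $\alpha:A\to A'$. In characteristic $p$, let $(c_j)_{j\in\Sigma}$ be elements of $V$ lifting a $p$-basis of $\kappa$. Then $V$ is $p$-adically formally \'etale over the polynomial ring $\ZZ[(c_j)]$ (see \cite[\S\S26, 28, 29]{M}). In characteristic $0$, let $\Sigma=\emptyset$.

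For a finite subset $\Delta\subset\Sigma$ take variables $T=(T_j)_{j\in\Delta}$ and set $A_\Delta=A'[[T,Y_1,\ldots,Y_s]]$. There is a unique lifting $V\to A'[[T]]$ of $\alpha|_V$ which sends $c_j$ to $\alpha(c_j)+T_j$ for $j\in\Delta$ and to $\alpha(c_j)$ otherwise. Extend it to $A\to A_\Delta$ by $x_i\mapsto\alpha(x_i)+Y_i$. The images of a regular system of parameters of $A$, together with the $T_j$, are part of a regular system of parameters of $A_\Delta$. So $C_\Delta=A_\Delta\otimes_AB$, mapped to $S$ by $T,Y\mapsto0$, satisfies (1). Moreover, for $\Delta\subset\Delta'$ the ring $C_\Delta$ is the quotient of $C_{\Delta'}$ by a regular sequence.

Hence the closed subset of $\Spec S$ where $C_\Delta$ is not regular decreases as $\Delta$ grows, and it takes a smallest value. For (2) it is then enough to show that, given $\pp\in\Spec A$, the fiber of $A\to A_\Delta$ over $\pp$ is regular for some $\Delta$.

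Set $\bar A=A/pA$ if $A/\pp$ has characteristic $p>0$, and $\bar A=A$ otherwise. Let $h$ be the height of $\pp\bar A$. We claim that $\det(D_lf_i)\notin\pp\bar A$ for some $f_1,\ldots,f_h\in\pp\bar A$ and some derivations $D_1,\ldots,D_h$ of $\bar A$, chosen among the $\partial/\partial x_i$ and, in the first case, the $\partial/\partial c_j$.

In the first case $\bar A=\kappa[[x]]$, and Nagata's Jacobian criterion \cite[Theorem 30.10]{M} is the claim with arbitrary derivations of $\bar A$. Every derivation is a pointwise limit of linear combinations of the listed ones, and $\pp\bar A$ is closed, so these suffice. In the second case $A/\pp$ is finite and generically separable over a power series ring over $V$ in $s-h$ variables. Its module of continuous differentials over $V$ thus has rank at most $s-h$. So the Jacobian matrix of $\pp$ has rank at least $h$ modulo $\pp$, which proves the claim.

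Let $\Delta$ contain the indices $j$ which occur. The $D_l$ extend to $A_\Delta\otimes_A\bar A$ as $\partial/\partial Y_i$ or $\partial/\partial T_j$. Therefore $f_1,\ldots,f_h$ is a regular system of parameters of $\bar A_\pp$, and it is part of one in each localization of $A_\Delta\otimes_A\bar A$ at a prime over $\pp$. So the fiber is regular.
\end{proof}

Let $\fa=(a_1,\ldots,a_s)\subset D$. We call $D\to E$ an \emph{$\fa$-equivalence} if it induces isomorphisms on the Koszul homology of $a_1,\ldots,a_s$.

\begin{Lemma}\label{desc}
Consider a commutative square of local morphisms
$$\begin{CD}D@>>>E\\@VVV@VVV\\R@>>>S\end{CD}$$
whose rows are $\fa$-equivalences, with $E\to S$ surjective. Suppose that $E\to S$ factors through an $\fa$-tower $E\to E'$. Then $D\to R$ factors through an $\fa$-tower $D\to D'$ such that $D',E',R,S$ form a square of the same kind.
\end{Lemma}

\begin{proof}
We may assume that $E'$ is a localization of $E(W,b)$. The homotopy category of $\fa$-complexes is the thick subcategory of the derived category generated by the Koszul complex (see \cite[Lemma 3.14]{Th}). Hence $W'\to W'\otimes_DE$ is a quasi-isomorphism for every $\fa$-complex $W'$ over $D$. Applied to Hom complexes, this shows that base change is fully faithful on the homotopy category. That category is idempotent complete, so the essential image is thick, and base change is an equivalence. Over a local ring a bounded finite free complex is the sum of a minimal complex, determined by its homotopy type, and a split exact one. So $W\cong W'\otimes_DE$ as complexes, for some $\fa$-complex $W'$.

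Changing $b$ by a boundary amounts to a translation of $Z$. We may thus assume that $b$ comes from a cycle $b'\in W'_0$. Let $\zeta\in W'_1\otimes S$ be the image of $Z$. As $W'\otimes R\to W'\otimes S$ is a quasi-isomorphism, we can write $\zeta=\zeta'+\partial w$, where $\zeta'\in W'_1\otimes R$, $\partial\zeta'=b'$ and $w\in W'_2\otimes S$. Lifting $w$ to $W_2$ and translating again, we may assume $\zeta=\zeta'$. Map $D^+=D(W',b')$ to $R$ by $Z\mapsto\zeta'$, and let $D'$ be the corresponding localization.

We claim that $\Tor_i^D(D^+,E)=0$ for $i>0$. These modules are $\fa$-power torsion, since $D^+$ is flat outside $V(\fa)$. They embed in $H_i(D^+\Lo_DY)$, where $Y$ is the complex $D\to E$ in degrees $1,0$. Since $Y$ has no Koszul homology, $D^+\Lo_DY\cong\check C\otimes_DY$, where
$$\check C=\Big(\bigoplus_iD^+_{a_i}\to\bigoplus_{i<j}D^+_{a_ia_j}\to\cdots\Big)$$
is a bounded complex of flat $D$-modules in degrees $\leq0$. Thus $H_i(D^+\Lo_DY)$ vanishes for $i>1$. For $i=1$ it is contained in $\bigoplus_jD^+_{a_j}$, which has no $\fa$-power torsion. The claim follows.

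Hence $D^+\to D^+\otimes_DE=E(W,b)$ is an $\fa$-equivalence. The Koszul homology modules are modules over the common quotient of these two rings by $\fa$. Localizing this quotient, we see that $D'\to E'$ is an $\fa$-equivalence.
\end{proof}

The next lemma deals with the residue field extension, which may be infinite and inseparable.

\begin{Lemma}\label{res}
Let $(B,\mm)\to R$ be a local morphism of Noetherian local rings and $S=\hat R$. Suppose that $B\to S$ factors through a surjection $C\to S$, where $C$ is local and flat over $B$, with maximal ideal $\mm C$. Then there is a filtered system of $\mm$-towers $B\to B_\lambda$, flat with regular closed fibers, whose limit $D$ forms with $E=C$, $R$, $S$ a square of $B$-algebras as in Lemma \ref{desc}, for $\fa=\mm D$.
\end{Lemma}

\begin{proof}
Let $\mm=(a_1,\ldots,a_s)$, and let $\kappa$, $k$ be the residue fields of $B$, $R$. The ideal $\mm R$ is maximal, so $R\to S$ is an $\mm$-equivalence. Let $\tilde C\subset C$ be the preimage of $R$. It is a local ring, and $C/\tilde C=S/R$ has no Koszul homology. Hence $\tilde C/\mm\tilde C=k$.

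We construct a well ordered set of variables $Y=Y_0\sqcup Y_1\sqcup\cdots$, with $Y_j$ preceding $Y_{j+1}$, and a $B$-morphism $B[Y]\to\tilde C$. Start with any $Y_0\to\tilde C$ meeting every residue class. Call $y\in Y_j$ \emph{algebraic} if its residue in $k$ is algebraic over the field generated by $\kappa$ and the residues of the earlier variables. For such $y$ choose a polynomial $g_y$ over $B$, in $y$ and the earlier variables, which specializes to a nonzero scalar multiple of the minimal polynomial of this residue. The image of $g_y$ in $\tilde C$ has the form $\sum a_ic_{y,i}$. Put new variables $z_{y,1},\ldots,z_{y,s}$ in $Y_{j+1}$, send $z_{y,i}$ to $c_{y,i}$, and set
$$h_y=g_y-\sum_ia_iz_{y,i}.$$

Let $\lambda$ run through the finite subsets of $Y$ which contain, with each algebraic $y$, all the variables of $g_y$. Since $Y$ is well ordered, these are cofinal among the finite subsets. Let $\lambda^+$ consist of $\lambda$ and the $z_{y,i}$ with $y\in\lambda$ algebraic. Let $B_\lambda$ be the localization of
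$$B[\lambda^+]/(h_y:\ y\in\lambda\mbox{ algebraic})$$
at the kernel of the map to $k$. It is an $\mm$-tower. Indeed, first adjoin freely the variables of $\lambda^+$ which are not among these $z_{y,i}$, and then adjoin the solutions $(z_{y,i})_i$ of $h_y=0$ in increasing order of $y$.

The residue of a nonalgebraic $y\in\lambda$ stays transcendental over the field generated by $\kappa$ and the earlier variables of $\lambda$. For algebraic $y$, the polynomial $g_y$ still gives the minimal polynomial over that field. By induction on $|\lambda|$, the $g_y$ with $y\in\lambda$ form a regular system of parameters of the corresponding local ring of $\kappa[\lambda]$. As $h_y\equiv g_y$ modulo $\mm$, the ring $B_\lambda$ is flat over $B$ with regular closed fiber (see \cite[Corollary to Theorem 22.5]{M}). In the limit, $D$ is flat over $B$ and $D/\mm D=k=C/\mm C$. So $D\to\tilde C\subset C$ becomes an isomorphism after tensoring with any $B$-module of finite length. Applying this to the Koszul homology of $B$, we see that $D\to C$ is an $\mm$-equivalence.
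\end{proof}

\begin{Theorem}\label{loc}
Let $(B,\mm)\to R$ be a local morphism from a local G-ring to a regular local ring. Suppose that $B$ is regular at all nonmaximal primes of $R$. Then $B\to R$ factors through an $\mm$-tower $B\to B'$ with $B'$ regular.
\end{Theorem}

\begin{proof}
Let $S=\hat R$, let $k$ be its residue field, and take $B\to C\to S$ as in Lemma \ref{coh}. Nonmaximal primes of $S$ lie over nonmaximal primes of $R$, so $C\to S$ satisfies the hypothesis of Theorem \ref{surj}. The preimage of $R$ is dense in $C$, so it contains elements which give a regular system of parameters of $C/\mm C$. Send variables $y$ to them. By the fiberwise criterion $B[y]_{(\mm,y)}\to C$ is flat, and its closed fiber is $k$. Replacing $B$ by the $\mm$-tower $B[y]_{(\mm,y)}$, we may assume that $\mm C$ is maximal.

Take $D=\varinjlim B_\lambda$ from Lemma \ref{res} and a regular $\mm$-tower $C\to C'$ from Theorem \ref{surj}. Lemma \ref{desc} gives an $\mm$-tower $D\to D'$ mapping to $R$, and an $\mm$-equivalence $D'\to C'$. The Koszul complex of generators of $\mm$ on $k$ has zero differential, so $C'\Lo_{D'}k=k$. By base change,
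$$H_2(D',k,k)=H_2(C',k,k)=0.$$

A bounded finite free complex is an $\mm$-complex exactly when some power of each generator of $\mm$ is null-homotopic on it. So the tower $D\to D'$ involves finitely many elements and equations, and it descends to some $B_{\lambda_0}$. By base change and localization we get $\mm$-towers $B_\lambda\to B'_\lambda$ for $\lambda\geq\lambda_0$, mapping to $R$, with limit $D'$. We show that $H_2(B'_\lambda,k,k)=0$ for large $\lambda$, which will end the proof.

Consider the exact sequences
\begin{gather*}
H_2(B,k,k)\to H_2(B_\lambda,k,k)\to H_1(B,B_\lambda,k),\\
H_2(B_\lambda,k,k)\to H_2(B'_\lambda,k,k)\to H_1(B_\lambda,B'_\lambda,k).
\end{gather*}
By flatness $H_1(B,B_\lambda,k)=H_1(B/\mm,B_\lambda/\mm B_\lambda,k)$. So the last map of the first sequence factors through $H_2(B_\lambda/\mm B_\lambda,k,k)=0$, and $H_2(B,k,k)\to H_2(B_\lambda,k,k)$ is onto. The finite dimensional space $H_2(B,k,k)$ maps to zero in $\varinjlim H_2(B'_\lambda,k,k)=0$, hence already for large $\lambda$. For such $\lambda$, the space $H_2(B'_\lambda,k,k)$ embeds in $H_1(B_\lambda,B'_\lambda,k)$.

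Write $B'_\lambda$ as a localization of $B_\lambda[Z_1,\ldots,Z_m]/I_\lambda$, with $I_\lambda$ extended from $I_{\lambda_0}$. Then $H_1(B_\lambda,B'_\lambda,k)$ is the kernel of the Jacobian map $I_\lambda\otimes k\to k^m$. These spaces are finite dimensional and their transition maps are surjective, hence eventually bijective. So for large $\lambda$ the space $H_2(B'_\lambda,k,k)$ embeds in $H_2(D',k,k)=0$.
\end{proof}

\section{Regular rings and regular schemes}

A Noetherian scheme $X$ is \emph{divisorial} if it is covered by affine open sets of the form $X_f$, with $f$ a section of a line bundle. A scheme which is affine and of finite type over $X$ is then divisorial too. Every coherent sheaf on $X$ is a quotient of a vector bundle (always of finite rank). Hence every complex of quasi-coherent sheaves with bounded coherent homology receives a quasi-isomorphism from a bounded below complex of vector bundles (see \cite[\S2]{TT}).

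In the next two lemmas $X$ is divisorial, $\varphi:T\to X$ is an affine morphism of Noetherian schemes, and $Y\subset X$ is a closed subscheme.

\begin{Lemma}\label{glob}
Let $q\in T$ with $x=\varphi(q)\in Y$, let $D=\cO_{X,x}$, and let $\fa\subset D$ be the ideal of $Y$. Suppose that $D\to\cO_{T,q}$ factors through an $\fa$-step $D\to D'$. Then $\varphi$ factors through an affine morphism of finite type $X'\to X$, smooth over $X\setminus Y$, such that the local ring of $X'$ at the image of $q$ is a localization of a polynomial $D'$-algebra, compatibly with the maps to $\cO_{T,q}$.
\end{Lemma}

\begin{proof}
Let $D'$ be a localization of $D(W,b)$, and let $\zeta\in W_1\otimes\cO_{T,q}$ be the image of $Z$. Let $P$ be the cone of $b^\vee:W^\vee\to D$ and $M=\Coker(P_1\to P_0)$. Then $\Sym M\cong D[Z,s]/(\partial Z-sb)$, and $D\to P$ is a quasi-isomorphism outside $V(\fa)$.

Spread $D\to P$ out to an open neighborhood of $x$ on which it is a quasi-isomorphism outside $Y$. Glue $P$, in the derived category, with the structure sheaf of $X\setminus Y$. The result has bounded coherent homology, so it extends from the union of these two open sets to such a complex on $X$. Represent the extension by a bounded below complex $\mathcal E$ of vector bundles, and set $\mathcal M=\Coker(\mathcal E_1\to\mathcal E_0)$. By the uniqueness of minimal complexes, each stalk of $\mathcal M$ is determined up to free summands by the quasi-isomorphism class of the stalk of $\mathcal E$. So $\mathcal M$ is locally free outside $Y$. After adding a free sheaf to $\mathcal M$, we have $\mathcal M_x\cong M\oplus D^r$ for some $r$.

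The point $(Z,s)=(\zeta,1)$, extended by zero on $D^r$, is a germ $\mu$ at $q$ of a map $\varphi^*\mathcal M\to\cO_T$. Choose a section $f$ of a line bundle such that $X_f$ is an affine neighborhood of $x$. Since $\varphi^{-1}(X_f)$ is affine, $g\mu$ is defined on it for some function $g$ with $g(q)\neq0$. For large $m$, the map $f^mg\mu$ extends to a map $\varphi^*\mathcal M\to\varphi^*\mathcal L$ on $T$, where $\mathcal L$ is the $m$-th power of the line bundle. This lifts $\varphi$ to
$$X'=\Spec_X\Sym(\mathcal M\otimes\mathcal L^{-1}),$$
which is a vector bundle over $X\setminus Y$. After trivializing $\mathcal L$ at $x$, the lifting is given at $q$ by $(Z,s)=(u\zeta,u)$ with $u$ a unit. Finally $(\Sym M)[s^{-1}]\cong D(W,b)[s,s^{-1}]$, the generic solution being $Z/s$, and $Z/s$ maps to $\zeta$.
\end{proof}

The following variant of Jouanolou's trick replaces the passage to an open subset, which need not be an affine morphism.

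\begin{Lemma}\label{shr}
If $\varphi^{-1}(Y)=\emptyset$, then $\varphi$ factors through a smooth affine morphism $X'\to X$ whose image does not meet $Y$.
\end{Lemma}

\begin{proof}
Choose a surjection from a vector bundle onto the ideal of $Y$. Let $\mathcal F$ be its Koszul complex, and $\beta:\mathcal F^\vee\to\cO_X$ the dual of the inclusion of $\mathcal F_0=\cO_X$. The complex $\mathcal F\otimes\varphi_*\cO_T$ is exact, so $\RHom(\mathcal F^\vee,\varphi_*\cO_T)=0$. Hence $\beta$ lifts, in the derived category of quasi-coherent sheaves, to the complex $\cO_X\to\varphi_*\cO_T$ placed in degrees $0,-1$. Represent the lifting by a chain map from a bounded below complex $\mathcal E$ of vector bundles quasi-isomorphic to $\mathcal F^\vee$. It consists of $\beta_0:\mathcal E_0\to\cO_X$ and $\gamma:\mathcal E_{-1}\to\varphi_*\cO_T$, with $\beta_0\partial=0$ and $\gamma\partial=\beta_0$ in $\varphi_*\cO_T$. So $\gamma$ lifts $\varphi$ to
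$$X'=\Spec_X\big(\Sym(\mathcal E_{-1})/(\partial w-\beta_0(w):\ w\in\mathcal E_0)\big).$$
Outside $Y$ the complex $\mathcal E$ is locally split exact, so there $X'$ is locally an affine space. A point of $X'$ over $Y$, with values in a field $k$, would be a null-homotopy of $\beta\otimes k$. There is none, because $\mathcal F\otimes k$ has zero differential and so $H_0(\beta\otimes k)\neq0$.
\end{proof}

\begin{Proposition}\label{fact}
Let $\varphi:T\to X$ be an affine morphism from a regular Noetherian scheme to a divisorial quasi-excellent scheme. Then $\varphi$ factors through a regular scheme $X'$, affine and of finite type over $X$, which is smooth over the regular locus of $X$.
\end{Proposition}

\begin{proof}
Let $Y=\Sing X$. We fix $T$ and use Noetherian induction on the closed subset $\varphi^{-1}(Y)$. If it is empty, we apply Lemma \ref{shr}. Otherwise let $q$ be one of its generic points. Theorem \ref{loc} applies to $B=\cO_{X,\varphi(q)}\to\cO_{T,q}$. It gives a regular tower $B\to B'$ for the maximal ideal of $B$, hence also for the ideal of $Y$.

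Apply Lemma \ref{glob} to the steps of this tower in turn. Each time we replace $Y$ by its preimage, and we base change the remaining steps to the localized polynomial algebra just obtained. We get $T\xrightarrow{\varphi_1}X_1\to X$, where $X_1$ is affine and of finite type over $X$, and smooth over $X\setminus Y$. Its local ring at $\varphi_1(q)$ is a localization of a polynomial $B'$-algebra, so it is regular. Thus
$$\varphi_1^{-1}(\Sing X_1)\subset\varphi^{-1}(Y)\setminus\{q\}.$$
The induction hypothesis for $\varphi_1$ gives $X'\to X_1$. Since $X_1$ is regular over $X\setminus Y$, the composite $X'\to X$ is smooth over $X\setminus Y$.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{main}
Let $X$ be a quasi-excellent Noetherian scheme and $T$ a regular Noetherian scheme with affine diagonal, for instance a separated one. Let $T\to X$ be any morphism. Then $T$ is a filtered projective limit of regular $X$-schemes of finite type, with affine transition maps. If $X$ and $T$ are affine, these schemes can be taken affine. Thus every regular ring which is an algebra over a quasi-excellent ring $A$ is a filtered inductive limit of regular $A$-algebras of finite type.
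\end{Theorem}

\begin{proof}
First suppose that $X$ is divisorial and $T\to X$ is affine; this covers the affine case. The factorizations $T\to X'\to X$, with $X'$ affine and of finite type over $X$, form a cofiltered category with limit $T$. By Proposition \ref{fact} applied to $T\to X'$, every object receives a morphism from a regular one. So the regular objects form a cofiltered full subcategory with the same limit.

In general, by relative Noetherian approximation \cite[Tag 09MV]{SP}, $T$ is a filtered projective limit of $X$-schemes $X_i$ of finite type, with affine transition maps. The scheme $T$ is divisorial (see \cite[\S1]{BS}): in a connected component, the complement of a nonempty affine open set has pure codimension one, so it supports a Cartier divisor. Choose finitely many sections of line bundles whose nonvanishing loci are affine and cover $T$. They descend to some $X_i$, and for large $i$ their nonvanishing loci are affine and cover $X_i$ (see \cite[Appendix C]{TT}). Now apply the first case to $T\to X_i$.
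\end{proof}

\begin{Corollary}\label{Z}
Every regular ring is a filtered inductive limit of regular rings of finite type over $\ZZ$. Every regular semilocal ring is a filtered inductive limit of regular semilocal rings essentially of finite type over $\ZZ$.
\end{Corollary}

\begin{proof}
Take $A=\ZZ$. For the second statement, semilocalize each term at the contractions of the maximal ideals. In the local case this gives Theorem \ref{pop}.
\end{proof}

\begin{Corollary}\label{sm}
In Theorem \ref{main}, suppose that the morphism $T\to X$ is regular. Then the approximating schemes can be taken smooth over $X$. In particular, a separated regular Noetherian scheme over a perfect field is a filtered projective limit of smooth schemes of finite type, with affine transition maps.
\end{Corollary}

\begin{proof}
Let $T\to X'$ be one of the regular objects in the proof of Theorem \ref{main}. For $q\in T$ let $A\to B\to R$ be the corresponding local rings of $X$, $X'$, $T$, and let $k$ be the residue field of $R$. Since $H_2(B,k,k)=0$, the map $H_1(A,B,k)\to H_1(A,k,k)$ is injective. It factors through $H_1(A,R,k)$, which vanishes because $A\to R$ is regular (see \cite{An}). So $H_1(A,B,k)=0$, and $X'\to X$ is smooth at the image of $q$. Lemma \ref{shr}, applied to the nonsmooth locus of $X'$, shows that the smooth objects are cofinal.
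\end{proof}

The hypothesis on the base cannot be weakened. The proof below is in the spirit of Grothendieck's theorem that resolution of singularities implies quasi-excellence \cite[7.9.5]{EGA}.

\begin{Theorem}\label{conv}
For a Noetherian ring $A$ the following are equivalent:
\begin{enumerate}
\item $A$ is quasi-excellent,
\item Question \ref{q} has a positive answer for every $R$,
\item Question \ref{q} has a positive answer whenever $R$ is a field or a complete discrete valuation ring.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Theorem \ref{main}, only $(3)\Rightarrow(1)$ needs a proof. Let $E$ be an $A$-algebra of finite type. By (3), every morphism from $E$ to a field or a complete discrete valuation ring factors through a regular $E$-algebra $E'$ of finite type.

If $E$ is a domain, apply this to its fraction field. By generic freeness, $E'_f$ is faithfully flat over $E_f$ for some $f\neq0$, so $E_f$ is regular. Thus every domain of finite type over $A$ has a nonempty regular open subset. By Nagata's criterion \cite[Theorem 24.4]{M}, all $A$-algebras of finite type have open regular loci.

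Now let $B$ be a local ring of $E$. We claim that $\hat B$ is regular at every prime lying over the regular locus of $B$. Otherwise there is a nonunit $f\in B$ such that $B_f$ is regular and $\hat B_f$ is not. Choose $\pp\in\Spec\hat B$ which gives a maximal ideal of $\hat B_f$, with $\hat B_\pp$ not regular. Then $(\hat B/\pp)_f$ is a field, so $\dim\hat B/\pp=1$. The normalization $R$ of $\hat B/\pp$ is a complete discrete valuation ring. Factor $E\to R$ through a regular ring $E'=E[x]/I$ of finite type.

The local rings of $E'$ and $E'\otimes_E\hat B$ at the maximal ideal of $R$ have the same completion. Hence $E'\otimes_E\hat B$ is regular at that ideal, and so also at the prime $(0)$ of $R$. Both $E[x]$ and $E'$ are regular at $(0)$, so $I$ is generated there by a regular sequence. By flatness this sequence stays regular in the local ring of $\hat B[x]$ at $(0)$. The quotient by it is regular, so $\hat B[x]$ is regular at $(0)$. Therefore $\hat B_\pp$ is regular, a contradiction.

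Finally, let $\pp\subset\rr$ be primes of $A$ and $K$ a finite extension of the fraction field of $A/\pp$. Choose a domain $E\supset A/\pp$, finite over $A$, with fraction field $K$. Then $\widehat{A_\rr}\otimes_AK$ is the product of the generic formal fibers of the local rings of $E$ over $\rr$. These are regular by the claim, so $A$ is a G-ring.
\end{proof}

\begin{thebibliography}{AFH}

\bibitem[An]{An} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Grundlehren Math. Wiss. 206, Springer, 1974.

\bibitem[AFH]{AFH} L. L. Avramov, H.-B. Foxby, B. Herzog, \emph{Structure of local homomorphisms}, J. Algebra 164 (1994), 124--145.

\bibitem[BS]{BS} H. Brenner, S. Schr\"oer, \emph{Ample families, multihomogeneous spectra, and algebraization of formal schemes}, Pacific J. Math. 208 (2003), 209--230.

\bibitem[EGA]{EGA} A. Grothendieck, J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, Seconde partie}, Publ. Math. IH\'ES 24 (1965).

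\bibitem[HKR]{HKR} J. Hekking, A. A. Khan, D. Rydh, \emph{Deformation to the normal bundle and blow-ups via derived Weil restrictions}, arXiv:2511.19412.

\bibitem[Ho]{Ho} M. Hochster, \emph{Solid closure}, Contemp. Math. 159 (1994), 103--172.

\bibitem[M]{M} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[N]{N} A. N\'eron, \emph{Mod\`eles minimaux des vari\'et\'es ab\'eliennes sur les corps locaux et globaux}, Publ. Math. IH\'ES 21 (1964).

\bibitem[P1]{P1} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986), 85--115.

\bibitem[P2]{P2} D. Popescu, \emph{Polynomial rings and their projective modules}, Nagoya Math. J. 113 (1989), 121--128.

\bibitem[P3]{P3} D. Popescu, \emph{On a question of Swan}, with an appendix by K. \v{C}esnavi\v{c}ius, Algebr. Geom. 6 (2019), 716--729.

\bibitem[Q]{Q} D. Quillen, \emph{Homotopical algebra}, Lecture Notes in Math. 43, Springer, 1967.

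\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks Project}, stacks.math.columbia.edu.

\bibitem[Sw]{Sw} R. G. Swan, \emph{N\'eron--Popescu desingularization}, in Algebra and Geometry (Taipei, 1995), International Press, 1998, 135--192.

\bibitem[Th]{Th} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem[TT]{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, in The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem[Tu]{Tu} A. Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.

\end{thebibliography}

\end{document}
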